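\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hscale=0.7,vscale=0.75,centering]{geometry}

\newtheorem{Lem}{Lemma}[section]
\newtheorem{Prop}[Lem]{Proposition}
\newtheorem{Thm}[Lem]{Theorem}
\newtheorem{Cor}[Lem]{Corollary}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\theoremstyle{definition}
\newtheorem{Def}[Lem]{Definition}
\newtheorem{Rem}[Lem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\mc}{\mathcal}
\newcommand{\ol}{\overline}
\newcommand{\trop}{\mathrm{trop}}
\newcommand{\Top}{\mathrm{Gr}^W_{6g-6}}
\newcommand{\GC}{\mathrm{GC}}

\begin{document}
\setcounter{tocdepth}{1}
\title{The top-weight cohomology of the moduli space of spin curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for large $g$, the moduli spaces of even and of odd spin curves have nonzero top-weight cohomology in every degree from $3g-3$ to $4g-10$. Such cohomology can only occur in degrees $3g-3$ to $4g-5$. Its dimension grows faster than exponentially in each degree up to $(4-\delta)g$, and equals $g^{g+o(g)}$ in the middle degree. None of the classes we construct comes from the moduli space of curves. They are given by cycles on the moduli space of spin tropical curves.
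\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}

Let $\mc S_g^+$ and $\mc S_g^-$ be the moduli stacks of smooth complex curves of genus $g$ with an even, respectively odd, theta characteristic, and let $\pi$ be the forgetful map to $\mc M_g$. In degrees that are small compared with $g$, these spaces have the same rational cohomology as $\mc M_g$ (see \cite{H90} and \cite{Gal}). This paper concerns the opposite end, the cohomology of top weight $6g-6$. It vanishes in degrees below $3g-3$ for reasons of weight, and above $4g-5$ by Harer's theorem \cite{H86}.

Top-weight cohomology is determined by the boundary strata of a compactification. Chan, Galatius and Payne \cite{CGP} identified it, for $\mc M_g$, with the homology of Kontsevich's graph complex. They deduced from \cite{Wil} and \cite{Br} that it grows at least exponentially in degree $4g-6$, and they named spin curves as a case to which their method should apply. The relevant combinatorial object is now well understood. Caporaso, Melo and Pacini \cite{CMP} proved that the skeleton of Cornalba's compactification \cite{Co} is the moduli space $S_g^\trop$ of spin tropical curves. Abreu, Pacini and Taboada \cite{APT} related this space to the universal tropical Jacobians and, in the pointed case, refined it by means of quasistable spin curves. Our aim is to extract cohomology from it.

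The closest earlier results are the following. Borinsky \cite{Bo} showed that the top-weight Euler characteristic of $\mc M_g$ grows faster than exponentially; this does not locate classes in any given degree. Payne and Willwacher \cite{PW} used other weights to obtain exponential growth of $H^{4g-6-j}(\mc M_g)$ for finitely many values of $j$. Fullarton and Putman \cite{FP} found many classes in degree $4g-5$ for curves with full level structure. A related boundary complex, for cyclic \'etale covers, is studied in \cite{EHRSY}.

\subsection{Outline of the results}

Cohomology has rational coefficients throughout. We set
\[
N^i_{g,\pm}:=\ker\big(\pi_*\colon \Top H^i(\mc S_g^\pm)\to \Top H^i(\mc M_g)\big).
\]
This is a complement to the classes pulled back from $\mc M_g$. All our statements hold for both parities.

\begin{thma}
If $g$ is sufficiently large, then $N^i_{g,\pm}\ne0$ for every $i$ with $3g-3\le i\le 4g-10$.
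\end{thma}

Theorem A follows from two more precise results. The first covers all degrees that are not too close to $4g$.

\begin{thmb}
For every $\epsilon>0$ there is an integer $j_0$ such that
\[
\dim N^{4g-6-j}_{g,\pm}\ge j^{(1-\epsilon)j}\qquad\text{whenever } j_0\le j\le g-3.
\]
In particular, for fixed $\delta>0$, the dimension of $N^i_{g,\pm}$ grows faster than exponentially in $g$, uniformly for $3g-3\le i\le(4-\delta)g$. If $3g-3\le i\le 3g+o(g)$, then both $N^i_{g,\pm}$ and $\Top H^i(\mc S_g^\pm)$ have dimension $g^{g+o(g)}$.
\end{thmb}

\begin{thmc}
Let $j\ge1$ and $g\ge(j+1)(j+3)$. If $j\ge4$, or if $g-j$ is odd, then $N^{4g-6-j}_{g,\pm}\ne0$. In particular, $\Top H^{4g-7}(\mc S_g^\pm)\ne0$ for every even $g\ge8$.
\end{thmc}

By contrast, $\Top H^{4g-7}(\mc M_g)$ is expected to vanish for all $g$. This is the well-known conjecture that Kontsevich's graph complex has no first cohomology.

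For large $g$, the top-weight cohomology in degree $4g-6$ is nonzero by pullback from $\mc M_g$. We therefore leave undecided only the degree $4g-5$, the degree $4g-8$ for even $g$, and the degrees $4g-9$ and $4g-7$ for odd $g$. The genus threshold in Theorem A is effective but large, and we have not optimized it.

The proofs rest on the sign function of a spin graph. In Section \ref{sec:colors} we apply a Fourier transform, which replaces signs by two colors. An edge joining different colors then contracts to zero. In Section \ref{sec:cycles} we use this to associate a cycle to every bipartite graph with odd valences. We also show that an odd wheel of one color can be attached at a vertex of the other color. The obstruction to doing so is a boundary, by a computation special to spin graphs (Lemma \ref{lem:R}). The bipartite graphs provide the number of classes, and the wheels move them to the desired degree. In Section \ref{sec:proofs} we detect the resulting classes by cutting the wheels off again.

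\section{Preliminaries}

\subsection{Graphs}

Graphs are connected, and may have vertex weights and numbered legs. The valence of a vertex counts its legs. The genus is the first Betti number plus the sum of the weights. A graph is \emph{stable} if $2w(v)-2+\mathrm{val}(v)>0$ at every vertex. A stable graph of genus $g$ with $n$ legs has at most $3g-3+n$ edges. A \emph{bridge} is an edge whose removal leaves two connected components, called its \emph{sides}. A \emph{cyclic subgraph} is a set $P$ of edges having an even number of half-edges at each vertex. It contains no bridge.

Our chain complexes are spanned over $\Q$ by isomorphism classes of decorated graphs with an \emph{orientation} $e_1\wedge\dots\wedge e_k$, that is, an ordering of the edges. Reordering multiplies a generator by the sign of the permutation. Hence a graph is zero exactly when it has an \emph{odd} automorphism, meaning one that induces an odd permutation of the edges. The degree is the number of edges, and
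\[
\partial(\Gamma,e_1\wedge\dots\wedge e_k)=\sum_{i}(-1)^{i-1}(\Gamma/e_i,\;e_1\wedge\dots\wedge\widehat{e_i}\wedge\dots\wedge e_k).
\]
Contracting a loop raises the weight of its vertex by one. We call the graphs occurring in a chain its \emph{terms}. We reserve the word \emph{cycle} for chains, and call a closed path without repeated vertices a \emph{polygon}.

Let $\GC_h$ be the complex of stable graphs of genus $h$ without legs, modulo those with a loop or a positive weight. The \emph{wheel} $W_h$ consists of a polygon with vertices $1,\dots,h$ and edges $r_i=\{i,i+1\}$, called the rim, and of a hub joined to each vertex $i$ by an edge $s_i$. We orient it by $\bigwedge_i(s_i\wedge r_i)$.

\begin{Thm}[{\cite[Section 9]{Wil}, see also \cite[Section 2]{CGP}}]\label{thm:wheel}
For every odd $h\ge3$ there is a linear form $\sigma_h$ on the degree $2h$ part of $\GC_h$ such that $\sigma_h\circ\partial=0$ and $\sigma_h(W_h)=1$.
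\end{Thm}

\subsection{Spin graphs}

A \emph{spin graph} is a triple $(\Gamma,P,s)$, where $P$ is a cyclic subgraph of $\Gamma$ and $s\colon V(\Gamma/P)\to\Z/2\Z$ vanishes on the vertices of weight zero. Its parity is that of $\sum_v s(v)$. Under a contraction, $P$ is replaced by its image, and the signs of vertices that become identified are added. Let $K_{g,n}$ be the complex of stable spin graphs of genus $g$ with $n$ legs. We omit $n$ when it is zero, and write $K_g=K_g^+\oplus K_g^-$ according to parity.

\begin{Thm}[\cite{CGP}, \cite{CMP}]\label{thm:comparison}
There are isomorphisms $\Top H^{6g-6-k}(\mc S_g^\pm)\cong H_k(K_g^\pm)$, under which $\pi_*$ is induced by the chain map $(\Gamma,P,s)\mapsto\Gamma$.
\end{Thm}

Indeed, Cornalba's stack is a normal crossings compactification. By \cite[Section 5]{CGP}, the top-weight cohomology is therefore the reduced homology of the link of its skeleton. This identification is dual to the one for $W_0H^k_c$, which commutes with pullback by $\pi$. By \cite[Section 5]{CMP} the skeleton is $S_g^\trop$, compatibly with the forgetful maps. Finally, up to a shift by one, $K_g^\pm$ is the augmented cellular chain complex of the link (see \cite[Section 3]{CGP}).

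\section{The complex of colored graphs}\label{sec:colors}

In this section we change basis in $K_{g,n}$, pass to a smaller complex, and define the maps that will detect our classes.

\subsection{From signs to colors}

In the group algebra of $\Z/2\Z$, set $\mathsf r=\frac12([0]+[1])$ and $\mathsf b=\frac12([0]-[1])$. Then
\[
\mathsf r^2=\mathsf r,\qquad \mathsf b^2=\mathsf b,\qquad \mathsf r\mathsf b=0,\qquad \mathsf r+\mathsf b=[0].
\]
For fixed $(\Gamma,P)$, the sign functions form a basis of a tensor product of copies of this algebra, one for each vertex of $\Gamma/P$ of positive weight. We use instead the basis given by $\mathsf r$ and $\mathsf b$.

Thus $K_{g,n}$ is spanned by \emph{colored graphs}: pairs $(\Gamma,P)$ in which every vertex of $\Gamma/P$ of positive weight is red or blue. A vertex of $\Gamma$ takes the color of its image. It is \emph{plain} if it has no color, that is, if it has weight zero and does not meet $P$. The relations above give the rules for contracting an edge $e$:
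\begin{itemize}
\item[(1)] if $e$ joins a red vertex to a blue vertex, the result is zero;
\item[(2)] if $e$ is a loop at a plain vertex, the result is the sum of the two colorings of that vertex;
\item[(3)] otherwise the result is $\Gamma/e$ with the induced coloring.
\end{itemize}
Let $\iota$ be the chain involution exchanging the two colors. It acts as $\pm1$ on $K_g^\pm$. The map $\pi_*$ kills the graphs with a blue vertex, and forgets $P$ on all the others.

\begin{Def}
We let $G_{g,n}$ be the quotient of $K_{g,n}$ by the subcomplex of graphs with a loop or a positive weight. A colored graph is \emph{mixed} if it has both red and blue vertices. A chain is mixed if all its terms are.
\end{Def}

In a generator of $G_{g,n}$, each connected component of $P$ is red or blue. If two parallel edges are both in $P$, or both outside $P$, the generator is zero. A parallel pair with exactly one edge in $P$ is allowed. Contraction in $G_{g,n}$ neither creates nor destroys a color, so the mixed graphs span a direct summand $G^{\mathrm{mix}}_{g,n}$.

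\subsection{Removing loops and weights}

The next proof adapts the usual cancellation of loops against bridges in graph complexes (compare \cite{CGV} and \cite[Section 4]{CGP}).

\begin{Prop}\label{prop:lift}
Every mixed cycle in $G_g$ is the image of a mixed cycle in $K_g$.
\end{Prop}

\begin{proof}
A \emph{core} is a mixed graph without loops or weights whose plain vertices have valence at least $3$. Its colored vertices may be bivalent. At a colored vertex $v$ we consider the following operations, each of which raises the genus by one. The operations $\nu_v$ and $\mu_v$ add a loop at $v$, outside $P$ and in $P$ respectively. The operations $\ell^0_v,\ell^{\mathsf r}_v,\ell^{\mathsf b}_v$ add a bridge from $v$ to a new vertex carrying a loop. That loop is, respectively, outside $P$, a red component of $P$, or a blue component of $P$. New edges come first in the orientation, the bridge before the loop. Put
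\[
\beta_v=\nu_v-\mu_v,\qquad \alpha_v=\ell^0_v-\ell^{\mathsf r}_v-\ell^{\mathsf b}_v .
\]
The contractions of the loops cancel in $\beta_v$, and by rule (2) they cancel in $\alpha_v$. By rule (1), contracting the bridge in $\alpha_v$ gives $\beta_v$. So $\partial\alpha_v=\beta_v$ and $\partial\beta_v=0$. Also $\beta_v^2=0$, since $\beta_v$ has odd degree.

Let $L\subset K_g$ be spanned by the chains $\big(\prod_v\alpha_v^{a_v}\beta_v^{b_v}\big)\Gamma$ of genus $g$, where $\Gamma$ is a core and $a_v+b_v>0$ at each bivalent vertex. We claim that $L$ is a subcomplex. It remains to consider the edges of $\Gamma$. Contracting an edge that is parallel to no other gives zero or a chain of the same form. If $e$ and $e'$ are parallel and the chain is nonzero, then, say, $e\in P$ and $e'\notin P$, and no third edge is parallel to them. The two contractions add up to $\pm\beta_v\Gamma'$ times the old factors, where $\Gamma'$ is obtained by deleting $e'$ and contracting $e$ to a vertex $v$. The ends of $e$ meet other edges of $P$, so $v$ is colored in $\Gamma'$, and $\Gamma'$ is a core. This proves the claim.

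The projection $L\to G_g^{\mathrm{mix}}$ is surjective. Its kernel $L'$ is spanned by the chains whose core has genus less than $g$. It suffices to show that $L'$ is acyclic. Filter it by the number of edges of the core. The core and the exponents are recovered from the term in which all loops lie outside $P$, by deleting the loops and then the univalent vertices. Hence the associated graded complex is a direct sum, over the cores $\Gamma$ of genus less than $g$, of the $\mathrm{Aut}(\Gamma)$-coinvariants in the genus $g-g(\Gamma)$ part of
\[
\det\Q^{E(\Gamma)}\otimes\bigotimes_v A_v .
\]
Here $A_v$ is the free graded-commutative algebra on $\alpha_v$ and $\beta_v$, or its positive genus part if $v$ is bivalent. In genus $a>0$ it has basis $\alpha_v^a$ and $\alpha_v^{a-1}\beta_v$, and is acyclic. As $g-g(\Gamma)>0$, every summand is acyclic.
\end{proof}

\begin{Cor}\label{cor:criterion}
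Let $y_1,\dots,y_m\in G_g$ be mixed cycles of degree $k$, and fix a sign. If the cycles $y_a\pm\iota y_a$ are linearly independent in $H_k(G_g)$, then $\dim N^{6g-6-k}_{g,\pm}\ge m$.
\end{Cor}

\begin{proof}
Lift $y_a$ to a mixed cycle $\tilde y_a\in K_g$. The cycles $\tilde y_a\pm\iota\tilde y_a$ lie in $K_g^\pm$ and are independent in homology. They are mixed, so $\pi_*$ kills them. Now apply Theorem \ref{thm:comparison}.
\end{proof}

\subsection{Cutting bridges}

For $g\ge2$, let $\tau\colon G_{g,1}\to G_g$ be the map that forgets the leg, where an unstable result counts as zero. For odd $h\ge3$ define
\[
\Delta_h\colon G_{g+h,n-1}\to G_{g,n},\qquad \Delta_h(\Gamma)=\sum_{(b,\gamma)}\sigma_h(\pi_*\tau\gamma)\,\Gamma' .
\]
The sum runs over the bridges $b$ together with a side $\gamma$ that has genus $h$, has $2h$ edges and carries no leg of $\Gamma$. The other side is $\Gamma'$. Both sides receive a new leg in place of $b$, and the orientation of $\Gamma$ is written as $\gamma\wedge b\wedge\Gamma'$. A side $\gamma$ with a blue vertex contributes zero.

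\begin{Lem}\label{lem:maps}
We have $\tau\partial=\partial\tau$ and $\Delta_h\partial=-\partial\Delta_h$.
\end{Lem}

\begin{proof}
For $\tau$, the only case to check is that of a vertex carrying the leg and exactly two edges $e,e'$. Either both edges lie in $P$, or the vertex is plain, so rule (1) applies to neither. After forgetting the leg, $\Gamma/e$ and $\Gamma/e'$ are isomorphic and occur with opposite signs. All other contractions are killed by $\tau$.

The bridges of $\Gamma/e$ are the bridges of $\Gamma$ other than $e$. For a given bridge and side $\gamma$, the contractions of the edges of $\gamma$ contribute a multiple of $\sigma_h(\pi_*\tau\partial\gamma)=0$ to $\Delta_h\partial\Gamma$. The contractions of the edges of the other sides give $-\partial\Delta_h\Gamma$.
\end{proof}

\section{Cycles of colored graphs}\label{sec:cycles}

We construct three kinds of cycles. Two of them use the following form of the antisymmetrization familiar from Hochschild homology.

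\begin{Lem}\label{lem:shuffle}
Let $A$ be a set of at least three vertices. Consider colored graphs $\Gamma_\rho$, indexed by the cyclic orders $\rho$ of $A$, which differ only in a polygon of $P$ whose edges $r_a$ join $a$ to $\rho(a)$, for $a\in A$. Orient them by an ordering of the edge labels that does not depend on $\rho$. Then the contractions of the edges $r_a$ cancel in $\partial\sum_\rho\Gamma_\rho$.
\end{Lem}

\begin{proof}
Pair $(\rho,a)$ with $(\rho',a')$, where $a'=\rho(a)$ and $\rho'$ is obtained by exchanging $a$ and $a'$. The graphs $\Gamma_\rho/r_a$ and $\Gamma_{\rho'}/r_{a'}$ coincide. The edge leaving the merged vertex is called $r_{a'}$ in the first and $r_a$ in the second. If the orientation is $r_a\wedge r_{a'}\wedge\omega$, the two contributions are $r_{a'}\wedge\omega$ and $-r_a\wedge\omega$.
\end{proof}

\subsection{Bipartite graphs}

A \emph{pattern} is a simple graph $B$, possibly with legs, whose vertices are red or blue and have odd valence at least $3$, and in which every edge joins different colors. Let $\rho$ be a choice of cyclic order $\rho_x$ on the half-edges and legs at each vertex $x$. We form a colored graph $B_\rho$ by replacing each $x$ with a polygon of $P$ of the same color. The vertices of this polygon are the half-edges and legs $a$ at $x$, and its edge $r_a$ joins $a$ to $\rho_x(a)$. Fix an ordering of the edge labels and put
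\[
z_B=\sum_\rho B_\rho .
\]
If $B$ has $e$ edges and $n$ legs, then $B_\rho$ is trivalent, has genus $e+1$ and has $3e+n$ edges.

\begin{Prop}\label{prop:pattern}
The chain $z_B$ is a cycle. If $B$ runs over non-isomorphic patterns with no nontrivial automorphism, the classes of the cycles $z_B$ are linearly independent.
\end{Prop}

\begin{proof}
The edges of $B$ contract to zero by rule (1), and the other contractions cancel by Lemma \ref{lem:shuffle}. There are no boundaries in top degree, and $B$ is recovered from $B_\rho$ by contracting $P$. So it suffices to show that $z_B\ne0$.

An isomorphism $B_\rho\to B_{\rho'}$ induces the identity of $B$, hence fixes every vertex of $B_\rho$. Therefore $\rho'_x=\rho_x^{\pm1}$ for all $x$. Reversing $\rho_x$ permutes the labels by $r_a\mapsto r_{\rho_x(a)}$. This is a cyclic permutation of odd length, so it is even. Thus $B_\rho\ne0$, and all the terms isomorphic to it have the same sign.
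\end{proof}

We write $t\in G_{1,3}$ for the cycle of degree $3$ given by a single blue vertex with three legs. Its class is nonzero.

\begin{Lem}\label{lem:count}
Fix $\epsilon>0$. For all large $e$, there are at least $e^{(1-\epsilon)e}$ patterns with $e$ edges and no legs whose underlying uncolored graphs are pairwise non-isomorphic and have no nontrivial automorphism. The same holds for patterns with exactly one leg, placed at a blue vertex.
\end{Lem}

\begin{proof}
Choose $D\ge10$ with $D\equiv4\pmod 6$ and $(D^2-1)/(D^2+4D)>1-\epsilon$. Since $D^2+4D$ is prime to $3$, we can write
\[
e=(D^2+4D)q+3r,\qquad 1\le r\le D^2+4D,
\]
and $q$ is large when $e$ is.

Take $Dq$ red and $Dq$ blue \emph{inner} vertices, and divide each color into $D$ blocks of size $q$. Join each red block to each blue block by a perfect matching. One of these matchings is fixed in advance, and we delete $r$ fixed edges from it. Call the $2r$ ends of the deleted edges \emph{special}. The other matchings can be chosen in $(q!)^{D^2-1}$ ways. For large $e$ this exceeds $e^{(1-\epsilon)e}$.

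Add an \emph{outer} polygon with vertex set $\Z/2(Dq+r)\Z$, colored alternately. Join each outer vertex to one inner vertex of the opposite color, so that the special vertices receive two edges and the other inner vertices one. We do this in a fixed way, in which the outer neighbors of the special vertices are the pairs
\[
\{0,4\},\quad\{1,7\},\quad\text{and}\quad\{4a,4a+2\},\ \{4a+1,4a+3\}\ \text{ for } 2\le a\le r .
\]
The result is a pattern with valences $3$ and $D+1$. It has $D^2q-r+4(Dq+r)=e$ edges.

An isomorphism between two of these graphs preserves the trivalent vertices, so it restricts to a symmetry of the outer polygon. This symmetry permutes the displayed pairs and preserves distances, so it preserves both $\{0,4\}$ and $\{1,7\}$. The only nontrivial symmetry preserving the first pair is $a\mapsto4-a$, and it does not preserve the second. So the isomorphism fixes all outer vertices, and hence all inner ones. This proves the first statement.

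For the second, choose a blue inner vertex $u$ and two edges joining it to inner vertices. Detach these edges from $u$ and attach them to a new blue vertex carrying a leg. Now $u$ is the only vertex of valence $D-1$. The original graph is recovered by merging $u$ with the vertex carrying the leg, so the new graphs have the required properties.
\end{proof}

\subsection{A cycle of genus three}

\begin{Lem}\label{lem:x}
There is a cycle $x\in G_{3,1}$ of degree $6$, with nonzero class, whose terms have no bridge and have their leg at a blue vertex.
\end{Lem}

\begin{proof}
Write $\ol{ij}$ for an edge in $P$ and $ij$ for an edge outside $P$. Color $P$ blue, place the leg at the vertex $1$, and set
\begin{align*}
x_1&=14\wedge24\wedge34\wedge\ol{12}\wedge\ol{13}\wedge\ol{23}, & u_1&=12\wedge13\wedge\ol{12}\wedge\ol{13}\wedge\ol{23},\\
x_2&=14\wedge23\wedge\ol{12}\wedge\ol{13}\wedge\ol{24}\wedge\ol{34}, & u_2&=12\wedge23\wedge\ol{12}\wedge\ol{13}\wedge\ol{23},\\
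x_3&=12\wedge34\wedge\ol{12}\wedge\ol{13}\wedge\ol{24}\wedge\ol{34}.
\end{align*}
Listing the six contractions in order, we find
\begin{align*}
\partial x_1&=u_1-u_2-u_2+0+0+0,\\
\partial x_2&=0+0-u_1-u_1+u_2+u_2,\\
\partial x_3&=0+0+0+u_1+u_2+0.
\end{align*}
Each zero is a graph with a loop or with two parallel edges in $P$. Hence $x=4x_1+3x_2+2x_3$ is a cycle. The graphs $\tau x_a$ are pairwise non-isomorphic, and $\tau x_1\ne0$ because the complete graph on four vertices has no odd automorphism. So $\tau x$ is a nonzero cycle of top degree in $G_3$, and $x$ is not a boundary.
\end{proof}

\subsection{Rooted wheels}

A \emph{rooted graph} is a colored graph without legs, loops or weights, with a distinguished vertex $*$ not meeting $P$, whose other vertices are red or plain and have valence at least $3$. When contracting edges we treat $*$ as a blue vertex, and a graph with a loop counts as zero. This defines a complex $C$. Identifying the roots of two graphs gives a product on $C$ satisfying the Leibniz rule. An edge at the root is a \emph{spoke}.

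Fix an odd integer $h\ge3$. Let $R$ be the wheel $W_h$, rooted at its hub, with $P$ equal to the rim.

\begin{Lem}\label{lem:R}
We have $R=\partial U$ for a chain $U\in C$ whose terms have a red vertex and no bridge.
\end{Lem}

\begin{proof}
Let $I$ be the space of boundaries of such chains. In the following graphs, $P$ is the union of the polygons mentioned.
\begin{itemize}
\item $X_{a,b}$, for $a+b=h-1$, is a polygon with a chord $uv$. The two arcs between $u$ and $v$ have $a$ and $b$ interior vertices, and each interior vertex has a spoke.
\item $T_{a,b}$, for $a+b=h-2$, is defined in the same way, with one more spoke at $u$.
\item $D_{a,b}$, for $a+b=h-1$ and $a,b\ge1$, consists of disjoint polygons of lengths $a+1$ and $b+1$ joined by an edge. Each of their vertices not on that edge has a spoke. Contracting that edge gives a graph $E_{a,b}$.
\end{itemize}
None of these graphs has a bridge. Their spokes contract to zero by rule (1). An edge joining two vertices with spokes also contracts to zero, because it produces parallel spokes. Reversing an arc with $a$ interior vertices, each with a spoke, induces $\lfloor(a+1)/2\rfloor+\lfloor a/2\rfloor=a$ transpositions of the edges.

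\emph{Step 1: $E_{a,b}\in I$.} If $a$ is odd, reversing the first polygon is an odd automorphism, so $E_{a,b}=0$. Otherwise $a$ and $b$ are both even. In $D_{a,b}$, contract a polygon edge adjacent to the joining edge. That polygon becomes a closed arc with $a-1$ or $b-1$ interior vertices, and reversing it is an odd automorphism. Hence $\partial D_{a,b}=\pm E_{a,b}$.

\emph{Step 2: $T_{a,b}\in I$.} The reflection of $X_{a,b}$ that exchanges $u$ and $v$ and preserves both arcs is even, because $a+b$ is even. So the two end edges of an arc with interior vertices contribute equally to $\partial X_{a,b}$. If $a=0$, the chord and the edge parallel to it contract to graphs with a loop. Therefore
\[
\partial X_{0,h-1}=\pm2T_{0,h-2},\qquad
\partial X_{a,b}=\pm2T_{a,b-1}\pm2T_{a-1,b}\pm E_{a,b}\quad\text{for }a,b\ge1 .
\]
The assertion follows by induction on $a$.

\emph{Step 3: $R\in I$.} For a cyclic order $\rho$ of $\{1,\dots,h\}$, take a red polygon with edges $r_i$ joining $i$ to $\rho(i)$, and add a spoke $s_i$ at each $i\ge3$. Add a plain vertex, joined to $1$, $2$ and $*$ by edges $s_1$, $s_2$ and $b$. Call the result $Y_\rho$, and orient it by $b\wedge\bigwedge_i(s_i\wedge r_i)$. It has no bridge.

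In $\partial\sum_\rho Y_\rho$ the contractions of the $r_i$ cancel by Lemma \ref{lem:shuffle}, and $s_3,\dots,s_h$ contract to zero. Contracting $s_1$ or $s_2$ gives one of the graphs of Step 2. Contracting $b$ gives $R$ for every $\rho$, since a relabeling permutes the pairs $s_i\wedge r_i$. Thus $(h-1)!\,R\in I$.
\end{proof}

Now join the hub of $W_h$ to a new root by an edge $b$, called the \emph{stem}, and orient the result by $b\wedge\bigwedge_i(s_i\wedge r_i)$. Let $Z$ be the sum of the rooted graphs obtained by taking for $P$ each of the $2^h-1$ nonempty cyclic subgraphs of $W_h$, colored red.

\begin{Prop}\label{prop:psi}
The chain $\psi_h:=Z-U$ is a cycle of genus $h$ and degree $2h+1$.
\end{Prop}

\begin{proof}
Let $f$ be an edge of $W_h$, and choose a triangle $\{f,f_1,f_2\}$ containing it. After contracting $f$, the edges $f_1$ and $f_2$ are parallel, so the term is zero unless exactly one of them lies in $P$. Taking the symmetric difference with the triangle pairs off these subgraphs $P$. Paired terms differ by the transposition of $f_1$ and $f_2$, so they cancel.

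The stem contracts to zero unless the hub is plain, and this happens only when $P$ is the rim. Hence $\partial Z=R=\partial U$.
\end{proof}

\section{Top-weight classes}\label{sec:proofs}

\subsection{Attaching wheels}

Let $z\in G_{g_0,n}$ be a cycle whose terms have their last leg at a blue vertex. For a nonempty finite set $S$ of odd integers $h\ge3$, let $\psi_S=\prod_{h\in S}\psi_h$, in increasing order. We define $z\vee\psi_S$ by removing the last leg and identifying its vertex with the root. The rules for contracting an edge are the same before and after the identification. So the Leibniz rule holds, and $z\vee\psi_S$ is a mixed cycle.

We say that $h$ is \emph{absent} from $z$ if, in the terms of $z$, every side of a bridge that has genus $h$ and carries no leg is mixed.

\begin{Lem}\label{lem:cut}
Assume that $h$ is absent from $z$.
\begin{itemize}
\item[(1)] If $h\notin S$, then $\Delta_h(z\vee\psi_S)=0$.
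\item[(2)] We have $\Delta_h(z\vee\psi_h)=\pm(2^h-1)z$.
\item[(3)] If $n=1$, $h\in S$ and $\#S\ge2$, then $\tau\Delta_h(z\vee\psi_S)=\pm(2^h-1)\,z\vee\psi_{S\setminus\{h\}}$.
\item[(4)] If $z$ is mixed or $h\ne g_0$, then $\Delta_h\iota(z\vee\psi_S)=0$.
\end{itemize}
\end{Lem}

\begin{proof}
By Lemma \ref{lem:R}, a bridge in a term of $z\vee\psi_S$ is either a bridge of a term of $z$ or a stem.

In the first case, the side containing the root is mixed. The other side is also mixed if it has genus $h$ and no leg. Such a bridge contributes nothing to $\Delta_h$, before or after applying $\iota$.

In the second case, the side containing the root has a blue vertex. The other side is a wheel with red $P$, which contributes $\sigma_h(W_h)=1$ if its genus is $h$. Summing over $P$ gives (1), (2) and (3).

After applying $\iota$, the wheel has a blue vertex. The side containing the root can be free of blue vertices only if $\#S=1$ and the term of $z$ is not mixed, and then its genus is $g_0$. This gives (4).
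\end{proof}

\begin{Prop}\label{prop:main}
Let $z_1,\dots,z_m\in G_{g_0,1}$ be cycles of degree $2g_0+c$, linearly independent in homology, whose terms have their leg at a blue vertex. Let $\mc F$ be a family of sets, each consisting of $p\ge1$ odd integers $h\ge3$ with sum $g-g_0$. Assume that these integers are absent from every $z_a$. Assume also that all the $z_a$ are mixed, or that none of the integers equals $g_0$. Then
\[
\dim N^{4g-6-(c+p)}_{g,\pm}\ge m\cdot\#\mc F .
\]
\end{Prop}

\begin{proof}
For $S\in\mc F$, the mixed cycle $y_{a,S}=z_a\vee\psi_S$ has genus $g$ and degree $2g+c+p$. For $S=\{h_1,\dots,h_p\}$, the map
\[
\Phi_S=\Delta_{h_1}\circ(\tau\Delta_{h_2})\circ\dots\circ(\tau\Delta_{h_p})\colon G_g\to G_{g_0,1}
\]
acts on homology by Lemma \ref{lem:maps}. By Lemma \ref{lem:cut}, it kills every $\iota y_{a,S'}$, it kills $y_{a,S'}$ for $S'\ne S$, and it sends $y_{a,S}$ to a nonzero multiple of $z_a$. So, for either sign, the cycles $y_{a,S}\pm\iota y_{a,S}$ are independent in homology. We conclude by Corollary \ref{cor:criterion}.
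\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem B]
We may assume that $\epsilon<1$. Choose $j_0$ so that Lemma \ref{lem:count} holds for all $e\ge j_0$, and put $d=g-3-j\ge0$. We use the patterns $B$ given by that lemma. Each of their vertices meets at least two edges, so both sides of any bridge of $B_\rho$ are mixed. Thus every $h$ is absent from the cycles below.

\emph{Case 1: $d=0$.} Take the patterns with $j+2$ edges and no legs. The cycles $z_B$ are mixed, of genus $g$ and degree $3g-3=2g+j$. These patterns, together with those obtained by exchanging the colors, are pairwise non-isomorphic. By Proposition \ref{prop:pattern} the cycles $z_B\pm\iota z_B$ are independent in homology, and Corollary \ref{cor:criterion} applies.

\emph{Case 2: $d$ is odd.} Take the patterns with $j$ edges and one leg. The cycles $z_B$ have genus $g_0=j+1$ and degree $3j+1=2g_0+(j-1)$. Apply Proposition \ref{prop:main} with the single set $\{d+2\}$.

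\emph{Case 3: $d$ is even and positive.} Take the patterns with $j+1$ edges and no legs. Fix a half-edge at a blue vertex of $B$, and add a leg at the corresponding vertex of every $B_\rho$. By Lemma \ref{lem:shuffle} we obtain a cycle $z_B^\bullet$, of genus $g_0=j+2$ and degree $3j+3=2g_0+(j-1)$. These cycles are independent in homology, because $\tau z_B^\bullet=z_B$. Apply Proposition \ref{prop:main} with the single set $\{d+1\}$.

In each case we get at least $j^{(1-\epsilon)j}$ independent classes. For the last assertion it remains to show that $\dim K_g\le e^{O(g)}g^g$. A trivalent graph of genus $g$ is obtained by pairing the $2g$ leaves of a trivalent tree. There are at most $4^{2g}$ such trees, and at most $(2g)^g$ pairings of each. Every stable graph of genus $g$ is one of the at most $2^{3g}$ contractions of a trivalent graph. It has at most $2^g$ cyclic subgraphs, each with at most $2^g$ sign functions.
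\end{proof}

\begin{proof}[Proof of Theorem C]
Assume first that $g-j$ is odd. Since $g-3\ge j(j+4)=5+7+\dots+(2j+3)$, we can write $g-3$ as a sum of $j$ distinct odd integers $h\ge5$. Apply Proposition \ref{prop:main} to the cycle $x$ of Lemma \ref{lem:x}, with $g_0=3$, $c=0$ and $p=j$.

Now assume that $g-j$ is even and $j\ge4$. Consider the mixed cycle
\[
x'=(t\vee\psi_3)\vee\psi_5\in G_{9,1},
\]
of degree $21$. By Lemma \ref{lem:cut} we have $\Delta_3\Delta_5x'=\pm7\cdot31\,t$, so the class of $x'$ is nonzero. Every odd $h\ge7$ is absent from $x'$. Since $g-9\ge j^2-9=7+9+\dots+(2j-1)$, we can write $g-9$ as a sum of $j-3$ distinct odd integers $h\ge7$. Apply Proposition \ref{prop:main} to $x'$, with $g_0=9$, $c=3$ and $p=j-3$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Write $i=4g-6-j$, so that $4\le j\le g-3$. Take $j_0$ as in Theorem B for $\epsilon=1/2$, and let $g\ge(j_0+1)(j_0+3)$. Theorem B applies if $j\ge j_0$, and Theorem C applies otherwise.
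\end{proof}

\subsection{Related moduli spaces}

Our classes remain independent on every finite \'etale cover of $\mc S_g^\pm$, for example on the moduli spaces of $r$-spin curves with $r$ even. They also give classes on the moduli space $\mc R_g$ of curves with a nonzero $2$-torsion point of the Jacobian, through a classical relation between permutation representations.

\begin{Cor}
We have $\Top H^i(\mc R_g)\cong\Top H^i(\mc M_g)\oplus N^i_{g,+}\oplus N^i_{g,-}$. In particular, the lower bounds of Theorems A, B and C hold for $\mc R_g$.
\end{Cor}

\begin{proof}
Let $V=\mathbb F_2^{2g}$ with its symplectic form, and let $\mc Q$ be the $V$-torsor of quadratic refinements of the form. Every $\gamma\in\mathrm{Sp}(V)$ has a fixed point in $\mc Q$, as observed by Atiyah \cite{At}. Indeed, for $q\in\mc Q$ the linear form $q\circ\gamma-q$ vanishes on $\ker(\gamma-1)$. So it equals $l\circ(\gamma-1)$ for some linear form $l$, and $q-l$ is fixed.

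Hence $\gamma$ has as many fixed points in $\mc Q$ as in $V$, and $\Q[\mc Q]\cong\Q[V]$. Tensor with the cohomology of the moduli space with full level $2$ structure and take invariants. We get an isomorphism of mixed Hodge structures $H^i(\mc S_g^+)\oplus H^i(\mc S_g^-)\cong H^i(\mc M_g)\oplus H^i(\mc R_g)$, and the result follows.
\end{proof}

\begin{Rem}
The universal curve is smooth and proper, so $W_0H^k_c(\mc S_g^\pm)$ injects into $W_0H^k_c(\mc S_{g,1}^\pm)$. The space $Q^\trop_{g,1}$ of \cite[Theorem A]{APT} is a subdivision of $S^\trop_{g,1}$. Thus, for large $g$, the link of each of its two components has nonzero rational homology in every degree from $2g+3$ up to its dimension minus one, which is $3g-4$.
\end{Rem}

\end{document}
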